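# The sharp damping threshold for suppression of blow-up in the planar Keller–Segel PDE, and collapse of any number of bubbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the plane, a quadratic death term prevents blow-up in the parabolic-elliptic Keller–Segel PDE. We determine how far this term can be weakened. If it is at least $u^2\exp(-o(\sqrt{\log u}))$, then every solution is global, whatever its mass and without symmetry. Conversely, for every $\kappa>0$, a death term at most $u^2\exp(-\kappa\sqrt{\log u})$ allows finite-time blow-up. The singular solutions consist of $k$ bubbles at the vertices of a shrinking regular polygon, from which mass escapes at a rate exponentially small in $k$. Without damping, the same construction gives a collapse of mass $8\pi k$ at a single point for every $k\ge2$.

**MSC2020 subject classification:** 35B44, 35K55, 35Q92, 92C17.

## 1. Introduction

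The Keller–Segel PDE describes diffusing cells attracted by a signal of their own making. We study it in the plane, for cells that also divide at a constant rate $\nu$ and die at a density-dependent rate $g(u)$:
$$\partial_t u=\Delta u-\nabla\cdot(u\,K*u)+\nu u-u\,g(u),\qquad K(x)=-\frac{x}{2\pi|x|^2}.\tag{1.1}$$
Without births and deaths, a mass above $8\pi$ produces a singularity in finite time. The density then concentrates into *bubbles*, that is, aggregates of mass close to $8\pi$; see [1, 8, 12, 15].

We ask how large $g$ must be to rule this out. Tello and Winkler [16] proved that $g(u)=\mu u$ suffices on bounded domains of $\mathbb R^d$ when $\mu>(d-2)/d$. Cavallazzi, Richard and Tomašević [3] carried this over to mild solutions in the whole space, and derived the equation from branching particles that die where they are crowded. Their mechanism is as follows. Since $\nabla\cdot K=-\delta_0$, attraction acts as a source $u^2$, and the death term can be played against it.

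In dimension three, the condition on $\mu$ was shown to be sharp by Liu, Wang and Zhou [10], after the blow-up results of Winkler [17] and Fuest [7]. In the plane any $\mu>0$ works, so the threshold lies among subquadratic terms. On bounded planar domains, Xiang [18] showed that $u^2/\log^\gamma u$ is enough for $\gamma<1$, and Le [9] reached $\gamma=1$. In the opposite direction, Fuest [6] obtained planar blow-up for a damping whose coefficient vanishes at the singular point. These works leave open the range between $u^p$, $p>1$, and $u^2/\log u$. Theorem 1 locates the threshold for (1.1).

The answer depends on a second open problem, the existence of *multiple collapses*. Seki, Sugiyama and Velázquez [13] predicted by formal asymptotics that $k$ bubbles can collide exactly at the blow-up time. Collot, Ghoul, Masmoudi and Nguyen [4] proved this for $k=2$, with a precise profile and rate. Bubbles collapsing at distinct points are constructed in [2]. To our knowledge, no collision of three or more bubbles has been constructed, even for $g=0$. Theorem 2 provides one for every $k$.

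Both proofs compare death with aggregation through the mass carried by the bubbles. The total mass that can die in finite time is bounded. We show that any singularity is so concentrated that a death term above the threshold would exceed this bound. Below the threshold, a large ring of bubbles retains its small surplus of mass long enough to collapse.

We borrow several tools. The symmetrised weak formulation, and the analysis of rescaled limits leading to quantisation of mass, go back to Senba and Suzuki [14, 15]; see also [11]. The three-point inequality in Lemma 3.4 is due to Fournier and Tardy [5]. Self-similar configurations of point masses appear in [13].

**Organisation of the paper.** Section 2 contains the setting and the two theorems. Section 3 gathers the estimates used in both proofs. Theorem 1(a) is proven in Section 4. Theorem 2, which implies Theorem 1(b), is proven in Section 5.

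## 2. Preliminaries and main results

### 2.1 Notations and standard properties

We identify $\mathbb R^2$ with $\mathbb C$. We write $u_t=u(t,\cdot)$, $B_r=B(0,r)$, $\langle y\rangle=1+|y|$, and $\|\cdot\|_p$ for the $L^p$ norm. Vague convergence means convergence against $C_c(\mathbb R^2)$. Positive constants $c,C$ may change from line to line.

**Assumption 1.** The rate $\nu$ is non-negative, $g:[0,\infty)\to[0,\infty)$ is continuous, and $z\mapsto zg(z)$ is locally Lipschitz. The initial datum $u_0\in L^1\cap L^\infty$ is non-negative.

A *mild solution* on $[0,T]$ is a function $u\in C([0,T];L^1)\cap L^\infty([0,T];L^\infty)$ such that
$$u_t=e^{t\Delta}u_0-\int_0^t\nabla\cdot e^{(t-s)\Delta}(u_sK*u_s)\,ds+\int_0^te^{(t-s)\Delta}\big((\nu-g(u_s))u_s\big)\,ds.\tag{2.1}$$
The contraction argument of [3, Proposition 3.3] only needs a locally Lipschitz reaction term vanishing at $0$. It gives a unique maximal solution on $[0,T^*)$, which depends continuously on $u_0$ and is unbounded if $T^*<\infty$. This solution is non-negative and inherits the symmetries of $u_0$. Integrating (2.1) gives
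$$\|u_t\|_1+\int_0^t\!\!\int u\,g(u)\le e^{\nu t}\|u_0\|_1.\tag{2.2}$$
Dropping the death term in (2.1) and using $\|K*u\|_\infty^2\le C\|u\|_1\|u\|_\infty$ gives
$$\|u_t\|_\infty\le2\|u_0\|_\infty\quad\text{for }t\le c/(1+\|u_0\|_\infty),\tag{2.3}$$
where $c$ depends only on $\nu$ and on a bound for $\|u_0\|_1$.

### 2.2 The threshold for suppression of blow-up

**Theorem 1.** *Let Assumption 1 hold.*

*(a) Suppose that, for every $\kappa>0$, $g(z)\ge z\,e^{-\kappa\sqrt{\log z}}$ for all large $z$. Then $T^*=\infty$ for every $u_0$.*

*(b) Suppose that, for some $\kappa>0$,*
$$g(z)\le z\,e^{-\kappa\sqrt{\log z}}\quad\text{for all large }z.\tag{2.4}$$
*Then $T^*<\infty$ for some non-negative $u_0\in C_c^\infty$.*

Thus, whenever $\log(z/g(z))/\sqrt{\log z}$ has a limit in $[-\infty,\infty]$, all solutions are global if and only if this limit is non-positive.

**Remark 2.1 (Examples).** Let $\mu>0$. The death term $\mu u^2/\log^\gamma(e+u)$ suppresses blow-up for every $\gamma$. The term $\mu u^p$ never does for $1<p<2$. The term $\mu u^2\exp(-\log^\gamma(e+u))$, $\gamma>0$, does so exactly when $\gamma<1/2$.

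### 2.3 Collapse of $k$ bubbles

For $k\ge2$, set $a_j=2\sqrt{k-1}\,e^{2\pi ij/k}$, $0\le j<k$.

**Theorem 2.** *Let Assumption 1 and (2.4) hold. There is $k_0=k_0(\kappa)$ such that, for every $k\ge k_0$, some non-negative $u_0\in C_c^\infty$ has $T^*<\infty$ and satisfies, as $t\to T^*$:*

*(a) $u_t$ converges vaguely to the sum of $8\pi k\,\delta_0$ and an atomless measure;*

*(b) $(T^*-t)\,u_t(\sqrt{T^*-t}\,\cdot)$ converges vaguely to $8\pi\sum_j\delta_{a_j}$.*

*If $\kappa$ exceeds a universal constant, one can take $k_0=2$. In particular, every $k\ge2$ occurs when $g=0$.*

**Remark 2.2 (Heuristics on the threshold).** This remark is not used in the proofs. Let $\tau=-\log(T^*-t)$, and let $E$ be the mass of a bubble in excess of $8\pi$. In self-similar variables, the variance of the bubble is about $4E$, and diffusion carries mass away at a rate $\varepsilon E/\log(1/E)$. Hence $E\approx e^{-\sqrt{2\varepsilon\tau}}$. The death term in (2.4) removes mass at a rate of at most roughly $e^{-\kappa\sqrt\tau}/E$, which is negligible if $\varepsilon\ll\kappa^2$. For the polygon, $\varepsilon$ is exponentially small in $k$.

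**Remark 2.3 (Scope).** We do not treat bounded domains or the fully parabolic system. Theorem 1(a) gives no bound uniform in time, and Theorem 2 does not describe the inner profile of the bubbles.

## 3. *A priori* estimates

### 3.1 Weak formulation and continuation criterion

For a $C^1$ scale $\ell(t)>0$, set $w(\tau,y)=\ell^2u_t(\ell y)$ with $d\tau=dt/\ell^2$. Then $w$ solves an equation of the form
$$\partial_tu=\Delta u-\nabla\cdot\big(u\,(K*u+\beta x)\big)+q,\tag{3.1}$$
with $\beta=-\ell^{-1}d\ell/d\tau$ and $q=\ell^2(\nu-g(\ell^{-2}w))w$. The mass and the space-time integral of $|q|$ are unchanged.

From now on, a *solution* of (3.1) is a translated and dilated mild solution with $\|u_t\|_1\le M$ and $|\beta|\le M$. Constants may depend on $M$ unless they are called universal. Set
$$H_\varphi(x,y)=\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2},\qquad \mathcal G_u[\varphi]=\int u\,\Delta\varphi-\frac1{4\pi}\iint H_\varphi\,u(x)u(y).$$
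Note that $|H_\varphi|\le\|\nabla^2\varphi\|_\infty$. Since $K$ is odd, the weak formulation reads
$$\frac d{dt}\int\varphi u=\mathcal G_u[\varphi]+\int(\partial_t\varphi+\beta x\cdot\nabla\varphi)u+\int\varphi q.\tag{3.2}$$

The first lemma rests on the $L^p$ identity of [3, 16], with $p=2$.

**Lemma 3.1.** *(i) There is a universal $\epsilon_0>0$ such that the following holds. If $q\le Mu$, $\rho\le1$, and $\sup_x\int_{B(x,\rho)}u_t\le\epsilon_0$ for $t\in[t_1-\rho^2,t_1]$, then $\|u_{t_1}\|_2^2\le C\rho^{-2}$.*

*(ii) A mild solution that is bounded in $L^2$ on a finite interval $[0,T)$ has $T^*>T$.*

*Proof.* Since $\nabla\cdot K=-\delta_0$,
$$\frac d{dt}\|u\|_2^2+2\|\nabla u\|_2^2\le\|u\|_3^3+C\|u\|_2^2.$$
The Gagliardo–Nirenberg inequality on squares of side $\rho$ gives $\|u\|_3^3\le C_0\epsilon_0(\|\nabla u\|_2^2+\rho^{-2}\|u\|_2^2)$, with $C_0$ universal. Take $\epsilon_0=1/C_0$. By Nash's inequality, $Y=\|u\|_2^2$ satisfies $Y'\le-cY^2+C\rho^{-2}Y$. This proves (i).

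For (ii), the Hardy–Littlewood–Sobolev inequality gives
$$\|uK*u\|_3\le C\|u\|_6\|u\|_{3/2}\le C\|u\|_\infty^{5/6}.$$
Insert this in (2.1), drop the death term, and use $\|\nabla e^{t\Delta}\|_{L^3\to L^\infty}\le Ct^{-5/6}$. As $5/6<1$, Grönwall's lemma bounds $\|u_t\|_\infty$ on $[0,T)$. ∎

### 3.2 Localisation around a bubble

Fix a point $z$, a radius $r$, and a smooth cutoff $0\le\zeta\le1$ that is radial about $z$, equal to $1$ on $B(z,r)$ and supported in $B(z,2r)$. Define
$$v=\zeta u,\quad m=\int v,\quad \omega=\int_{r\le|x-z|\le3r}u+\int_{B(z,3r)}|q|,\quad b=\beta x+K*(u\mathbf 1_{|x-z|>3r}).$$
The field $b$ is bounded in $C^2(B(z,2r))$. Let $\xi$ be the centre of mass of $v$. Set $X=x-\xi$, $I_p=\int|X|^pv$ and $V=I_2$.

**Lemma 3.2.** *With constants depending on $M,z,r$,*
$$\frac d{dt}\int\psi v=\mathcal G_v[\psi]+\int\nabla\psi\cdot b\,v+O\big(\|\psi\|_{C^2(B(z,2r))}\,\omega\big).\tag{3.3}$$
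*If $m$ is bounded below and $\psi(t,\cdot)$ is locally bounded in $C^2$, then*
$$\frac d{dt}\int\psi(t,X)v=\int\partial_t\psi\,v+\mathcal G_v[\psi]+O\Big(\int|\nabla\psi|(|X|+I_1)v+\omega\Big),\tag{3.4}$$
$$\dot m=O(\omega),\qquad\dot\xi=O(1+\omega),\qquad\dot V=4m-\frac{m^2}{2\pi}+O(V+\omega).\tag{3.5}$$

*Proof.* Apply (3.2) to $\zeta\psi$. Every contribution involving a point of the annulus belongs to the error term. Pairs of points in $B(z,r)$ give $\mathcal G_v[\psi]$. Pairs with one point in $B(z,r)$ and one outside $B(z,3r)$ give the term with $b$. This proves (3.3).

Taking $\psi=1$ and $\psi=x_i$ yields $\dot m=O(\omega)$ and $\dot\xi=\bar b+O(\omega)$, where $\bar b=m^{-1}\int bv$. Since $|b-\bar b|\le C(|X|+I_1)$, (3.4) follows. The formula for $V$ is the case $\psi=|X|^2$. ∎

### 3.3 Moment identities

For centred variables $X,Y$, write $s=|X|^2$, $s'=|Y|^2$ and $d=|X\wedge Y|/|X-Y|$. Thus $d$ is the distance from the origin to the line $(XY)$, and $d^2\le\min(s,s')$. Define
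$$\mathcal T=\iint d^2\,v\,v,\qquad\mathcal Q=\int\operatorname{Re}(X^2)\,v,\qquad\psi_*=\tfrac14s^2\log s-\tfrac18s^2.$$

**Lemma 3.3.** *Assume $m\le10\pi$, and let $\phi=(s-s_0)_+$ with $s_0\ge0$. With universal constants,*
$$\mathcal G_v[|X|^4]=\Big(16-\frac{2m}\pi\Big)V+\frac2\pi\mathcal T,\tag{3.6}$$
$$\mathcal G_v[\operatorname{Re}(X^3\bar X)]=\Big(12-\frac{2m}\pi\Big)\mathcal Q+O(\sqrt{V\mathcal T}),\tag{3.7}$$
$$\mathcal G_v[\phi^3]\ge6\int s\phi\,v-CV^2,\tag{3.8}$$
$$\mathcal G_v[\psi_*]=2V+\Big(4-\frac m{2\pi}\Big)\int s\log s\,v-\frac1{2\pi}\iint d^2\log\frac1{\max(s,s')}\,v\,v+\mathcal R,\tag{3.9}$$
*where $-I_1^2\le\mathcal R\le5V$.*

*Proof.* If $\nabla\psi=G(s)X$, then $\Delta\psi=2G+2sG'$ and
$$H_\psi=\frac{G(s)+G(s')}2+\frac{G(s)-G(s')}{2(s-s')}\big(|X+Y|^2-4d^2\big).\tag{3.10}$$
The last bracket equals $(s-s')^2/|X-Y|^2$ and lies in $[0,4\max(s,s')]$. We use $\int Xv=0$ throughout.

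For $\psi=|X|^4$, (3.10) gives $H_\psi=4(s+s'+X\cdot Y)-8d^2$, whence (3.6).

For $\psi=\operatorname{Re}(X^3\bar X)$, we have $\Delta\psi=12\operatorname{Re}(X^2)$ and
$$H_\psi=\operatorname{Re}\Big[4(X^2+XY+Y^2)+3(X+Y)\frac{X\bar Y-Y\bar X}{\bar X-\bar Y}\Big].$$
The last term has modulus $6|X+Y|d$, so (3.7) follows from the Cauchy–Schwarz inequality.

For $\psi=\phi^3$, we have $G=6\phi^2\le6s^2$, and $G'$ is $12$-Lipschitz. Hence
$$0\le\frac{G(s)-G(s')}{s-s'}\le\frac{G(s)}s+\frac{G(s')}{s'}+12\min(s,s').$$
It follows that $\iint H_\psi vv\le2m\int Gv+CV^2$. Since $\Delta\psi-5G=24s\phi-18\phi^2\ge6s\phi$, we obtain (3.8).

For $\psi_*$, we have $G=s\log s$. When $s'\le s$, the difference quotient of $G$ is $\log s+\vartheta$ with $0\le\vartheta\le\sqrt{s'/s}$. Therefore
$$H_{\psi_*}=G(s)+G(s')+(X\cdot Y-2d^2)\log\max(s,s')+\mathcal R_0,\qquad0\le\mathcal R_0\le3|X||Y|.$$
Finally, Fubini's theorem and the centring give
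$$-\iint X\cdot Y\log\max(s,s')\,vv=\int_0^\infty\Big|\int_{s<\sigma}Xv\Big|^2\frac{d\sigma}\sigma.$$
The squared term is at most $\min(m^2\sigma,V^2/\sigma)$, so this integral lies in $[0,2mV]$. This proves (3.9). ∎

### 3.4 A two-point estimate

Set $\gamma_h(x)=e^{-|x|^2/8h}$, $P=\iint\gamma_h(x-y)\,v(x)v(y)$ and $W=m^2-P$. The quantity $W$ is non-increasing in $h$.

**Lemma 3.4.** *For every $\epsilon_1>0$ there is $c_1>0$, depending only on $\epsilon_1$, with the following property. If $7\pi\le m\le9\pi$, $0<h(t)\le1$ and $\dot h=-1$, then*
$$h\dot W\ge c_1W\mathbf 1_{\{P\ge\epsilon_1\}}-C(|m-8\pi|+\omega+h).$$

*Proof.* Use (3.3) with $\psi=\gamma_h*v$, whose $C^2$ norm is $O(1/h)$. After symmetrisation, the term with $b$ is $O(1)$. Moreover $(-\partial_h+2\Delta)\gamma_h=-\gamma_h/h$. Symmetrising the cubic term, we get
$$h\dot P=\Big(\frac m{8\pi}-1\Big)P-\frac1{24\pi}\iiint S\,vvv+O(\omega+h),\qquad S=\Big(\sum_i\gamma_h(A_i)A_i\Big)\cdot\Big(\sum_i\frac{A_i}{|A_i|^2}\Big).$$
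Here $A_1+A_2+A_3=0$ are the sides of the triangle formed by the three integration variables, ordered by increasing length.

As in [5], subtract from each factor of $S$ the multiple of $\sum A_i$ that cancels $A_2$. Each factor becomes a non-negative combination of $A_1$ and $-A_3$, and $A_1\cdot A_3\le0$. Hence
$$S\ge\big(\gamma_h(A_1)-\gamma_h(A_2)\big)\big(1-|A_1|^2/|A_2|^2\big)\ge0.$$

Now assume $P\ge\epsilon_1$, and rescale so that $8h=1$. Some unit ball has $v$-mass at least $m_1=m_1(\epsilon_1)\in(0,1]$. Let $\rho\le1$ be the least radius of a ball of mass $m_1$. By a covering argument, some ball $B(x_0,\rho/20)$ has mass at least $cm_1$. By minimality, $B(x_0,\rho/2)$ has mass at most $1$.

If two vertices lie in $B(x_0,\rho/20)$ and the third vertex $x$ lies outside $B(x_0,\rho/2)$, then $S\ge c\min(|x-x_0|^2,1)$. Most of the mass lies outside $B(x_0,\rho/2)$, so
$$\iiint S\,vvv\ge cm_1^2\int\min(|x-x_0|^2,1)\,v\ge c'm_1^2W.$$
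Since $\dot m=O(\omega)$, the lemma follows. ∎

## 4. Suppression of blow-up

Theorem 1(a) comes from the following description of an arbitrary singularity, valid for any $g$ satisfying Assumption 1.

**Proposition 4.1.** *Suppose that $T=T^*<\infty$, and set $\tau=-\log(T-t)$. Then $u_t$ converges vaguely as $t\to T$ to a finite measure $\mu_T$. This measure has at least one atom, and the mass of each atom is a multiple of $8\pi$. Moreover, there is $c>0$ such that, for all $t$ close to $T$, some ball of radius $\rho_t=\sqrt{T-t}\,e^{-c\sqrt\tau}$ has $u_t$-mass at least $1$.*

*Proof of Theorem 1(a).* Suppose that $T^*<\infty$. The set where $u_t\ge z_t:=(2\pi\rho_t^2)^{-1}$ carries mass at least $1/2$. Apply the hypothesis with $\kappa=c$. Since $\sqrt{\log z_t}\le\sqrt\tau+c$, we get for $t$ close to $T$
$$\int u_t\,g(u_t)\ge\tfrac12z_te^{-c\sqrt{\log z_t}}\ge\frac{c'}{T-t}.$$
This contradicts (2.2). ∎

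The rest of the section proves Proposition 4.1. In Subsections 4.1 and 4.2, all solutions have $\beta=0$.

### 4.1 Rigidity of limits

**Lemma 4.2.** *There is a universal $\eta_0\in(0,1)$ such that, if $\int_{B(z,4r)}u_t\le\eta_0$ for $|t-t_0|\le2h$, then*
$$\int_{|t-t_0|\le h}\int_{B(z,r)}u\le C_{r,h}\int_{|t-t_0|\le2h}\Big(\int_{B(z,r/4)}u+\int_{B(z,2r)}|q|\Big).$$

*Proof.* Let $\phi=(4r^2-|x-z|^2-r^2(t-t_0)^2/h^2)_+$ and $\varphi=\phi^p$ with $p\ge3$. For $x,y\in B(z,4r)$,
$$|H_\varphi|\le C_0p^2r^2\big(\phi(x)^{p-2}+\phi(y)^{p-2}\big),$$
with $C_0$ universal. For $y\notin B(z,4r)$, we have $|H_\varphi|\le2p\,\phi(x)^{p-1}$. Integrating (3.2) in time therefore gives
$$\iint\big[4p(p-1)|x-z|^2-C_0p^2r^2\eta_0-C_{r,h}\,p\big]\phi^{p-2}u\le\iint\phi^p|q|.$$
For $\eta_0$ small and $p$ large, the bracket is at least $1$ when $|x-z|\ge r/4$. It is bounded below elsewhere. Since $\phi\ge2r^2$ on the cylinder in the left-hand side of the statement, the lemma follows. ∎

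Let $u_n$ be solutions on an open interval $I$ whose sources $q_n$ tend to $0$ in $L^1_{loc}$. By (3.2), a subsequence converges vaguely, locally uniformly in time, to a vaguely continuous family of measures $(\mu_t)$. We call such a family a *limit flow*. The set $\mathcal O=\{(t,x):\mu_t(\{x\})<\eta_0\}$ is open, and each of its time slices $\mathcal O_t$ is the complement of a finite set.

**Lemma 4.3.** *Let $F\subset\mathcal O$ be compact and let $U$ be an open ball. There are a compact set $I'\subset I$ and a constant $C$ such that, for large $n$,*
$$\iint_Fu_n\le C\int_{I'}\Big(\int_Uu_n+\int_{B_C}|q_n|\Big).$$

*Proof.* Call $(t,x)$ *controlled* if such a bound holds for one of its neighbourhoods. Fix $t$. The set of controlled points $x$ is open and contains $U$.

Let $x\in\mathcal O_t$ be a limit of controlled points, and choose $r$ with $\mu_t(\bar B(x,6r))<\eta_0$. Then $u_n$ has mass at most $\eta_0$ in $B(x,5r)$, for large $n$ and times near $t$. Take a controlled point $z\in B(x,r/2)$, and apply Lemma 4.2 at $z$ finitely many times, with radii $4^{-j}r,\dots,r$. This shows that $x$ is controlled.

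Since $\mathcal O_t$ is connected, all its points are controlled. We conclude by compactness of $F$. ∎

**Lemma 4.4.** *If a limit flow vanishes on $I\times U$ for some open ball $U$, then each $\mu_t$ is a finite sum of atoms of mass exactly $8\pi$.*

*Proof.* By Lemma 4.3, $\mu$ vanishes on $\mathcal O$, so each $\mu_{t_0}$ has finite support. Localise around one of its atoms, with $r$ so small that $\bar B(z,3r)$ contains no other atom. The annulus lies in $\mathcal O_t$ for $t$ near $t_0$, so $\int\omega_n\,dt\to0$ on a neighbourhood of $t_0$.

Pass to the limit in (3.5). The mass $m$ is constant, $V(t_0)=0$, and
$$V(t)=\Big(4m-\frac{m^2}{2\pi}\Big)(t-t_0)+o(|t-t_0|).$$
Since $V\ge0$ on both sides of $t_0$, we must have $m=8\pi$. ∎

### 4.2 The variance of a bubble is controlled by its losses

Here we localise with $z=0$ and $r=1$.

**Proposition 4.5.** *For every $h>0$ there are $\eta,C>0$ with the following property. Suppose that $|m-8\pi|+V\le\eta$ and $|\xi|\le1/2$ on $[0,h]$, and that $\int_0^h\omega\le D$ with $0<D\le\eta$. Then*
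$$\sup_{[0,h]}\big(|m-8\pi|+V\big)\le CD\log(1/D).$$

*Proof.* Set $V_*=\sup_{[0,h]}V$ and $N=V_*^2+D$. Note that $|X|\le3$ on the support of $v$.

**Step 1: The variance is almost affine in time.** Let $\alpha=4m(0)-m(0)^2/2\pi$. By (3.5),
$$|V(t)-V(t')-\alpha(t-t')|\le C\Big|\int_{t'}^tV\Big|+CD.$$
Hence the affine function $V(h/3)+\alpha(t-h/3)$ has $L^1$ norm at most $C(\int_{h/3}^{2h/3}V+D)$ on $[h/3,2h/3]$. Both its coefficients obey the same bound. Grönwall's lemma then gives
$$V_*+\sup_{[0,h]}|m-8\pi|\le C\Big(\int_{h/3}^{2h/3}V+D\Big).\tag{4.1}$$

**Step 2: $\int_J(I_4+\mathcal T)\le C_JN$ for every compact interval $J\subset(0,h)$.** Fix $t_1<h$ and set
$$\phi=\big(|X|^2-\lambda^2(t-t_1)_+^2\big)_+,\qquad\lambda=3/(h-t_1).$$
Both $|\partial_t\phi^3|$ and $|\nabla\phi^3|(|X|+I_1)$ are at most $C|X|\phi^2$, and $C|X|\phi^2\le|X|^2\phi+C'\phi^3$. By (3.4) and (3.8),
$$\frac d{dt}\int\phi^3v\ge\int|X|^2\phi\,v-C\int\phi^3v-C(V^2+\omega).$$
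Multiply by $e^{Ct}$ and integrate over $[0,h]$. Since $\phi v=0$ at time $h$, we obtain $\int_0^{t_1}I_4\le CN$.

Next apply (3.4) and (3.6) to $|X|^4$ multiplied by a cutoff in time. We have $I_1I_3\le mI_4$, and $|m-8\pi|V\le CN$ by (4.1). This gives the bound on $\mathcal T$.

**Step 3: The first moment.** Let $J=[h/4,3h/4]$ and $\epsilon>0$. We show that, for $\eta$ small enough,
$$\int_JI_1^2\le\epsilon hV_*+C_\epsilon N.\tag{4.2}$$
Call $t\in J$ *bad* if $I_1(t)^2>\epsilon V(t)$, and set $J_t=[t-V(t),t+V(t)]$. We claim that there is $c_*>0$ such that, if $\eta\le c_*$, every bad $t$ satisfies
$$\int_{J_t}(\mathcal T+\omega)\ge c_*V(t)^2.\tag{4.3}$$

Otherwise, there are solutions $u_n$ and bad times $t_n$ violating (4.3) with $\eta=c_*=1/n$. Rescale $u_n$ parabolically around $(t_n,\xi(t_n))$, at the length $\sqrt{V(t_n)}\to0$, and extract a limit flow on $(-1,1)$. By (3.5), the rescaled centres tend to $0$ and the rescaled variances stay bounded. Thus each $\mu_t$ is centred and has mass $8\pi$, and $\int|x|\,d\mu_0\ge\sqrt\epsilon$.

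The rescaled integral of $\mathcal T$ tends to $0$. Moreover $2d^2\ge(X\wedge Y)^2/(s+s')$, which is a continuous function. By Fatou's lemma, for almost every $t$, $\mu_t$ is supported on a line through the origin.

Take $x\ne0$ in the support of $\mu_0$. A small ball around $x$ is charged at all times near $0$, so a small ball around $ix$ is charged at none of them. By Lemma 4.4, $\mu_0$ is a single atom. Being centred, it equals $8\pi\delta_0$, which is a contradiction. This proves (4.3).

By Vitali's covering lemma, there are disjoint intervals $J_{t_i}$ such that every bad $t$ lies in the fivefold enlargement of some $J_{t_i}$ with $V(t)\le2V(t_i)$. By (4.3) and Step 2,
$$\int_{\rm bad}V\le20\sum_iV(t_i)^2\le C_\epsilon N.$$
Since $I_1^2\le mV$, (4.2) follows.

**Step 4: The logarithmic moment.** Let $\rho=(V_*+D)^2$ and $\Lambda=\log(1/\rho)$. On the support of $v$,
$$d^2\log\frac1{\max(s,s')}\le\Lambda d^2+\rho,\qquad s|\log s|\le\Lambda s+\rho,$$
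$$|\psi_*|+|X||\nabla\psi_*|\le\epsilon|X|^2+C_\epsilon|X|^4,\qquad I_1\int|\nabla\psi_*|v\le CV^{3/2}.$$
Apply (3.4) and (3.9) to $\psi_*$ multiplied by a time cutoff supported in $J$ and equal to $1$ on $[h/3,2h/3]$. Steps 1–3 give
$$V_*\le C\epsilon V_*+CV_*^{3/2}+C_\epsilon\Lambda(V_*^2+D).$$
Choose $\epsilon$ small, then $\eta$ small. Since $\Lambda V_*\le2V_*\log(1/V_*)$, all terms containing $V_*$ are absorbed. Hence $V_*\le CD\log(1/D)$, and (4.1) concludes the proof. ∎

### 4.3 Concentration at the blow-up time: Proof of Proposition 4.1

**Step 1: Existence of an atom.** By (2.2), the mass is bounded by some $M$, and $q=(\nu-g(u))u$ is integrable on $(0,T)\times\mathbb R^2$. By (3.2), $u_t$ has a vague limit $\mu_T$, and for $\chi\in C_c^2$,
$$\Big|\int\chi u_t-\int\chi\,d\mu_T\Big|\le C\|\nabla^2\chi\|_\infty(T-t)+\|\chi\|_\infty\int_t^T\!\!\int|q|.\tag{4.4}$$
If $\mu_T$ had no atom, we would have $\sup_x\mu_T(B(x,\rho))\to0$ as $\rho\to0$. Then (4.4) and Lemma 3.1 would give $T^*>T$. So $\mu_T$ has an atom. Fix any atom and translate it to the origin.

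**Step 2: A monotone quantity.** Let $w$ be the dilation of $u$ with $\ell=\sqrt{T-t}$. Then $\beta=1/2$, and we denote the source by $q_w$. For $R$ large, set $\phi=(1-R^2/|y|^2)_+$ and $\varphi=1-\phi^3$. We have
$$\Delta\phi^3+\tfrac12y\cdot\nabla\phi^3=24R^4|y|^{-6}\phi-12R^2|y|^{-4}\phi^2+3R^2|y|^{-2}\phi^2.$$
For $|y'|\le|y|/2$,
$$|H_{\phi^3}(y,y')|\le CR^2\big(|y|^{-4}\phi(y)^2+|y'|^{-4}\phi(y')^2\big).$$
For $|y|/2\le|y'|\le|y|$, (3.10) gives $|H_{\phi^3}|\le CR^2|y|^{-4}\phi(y)$. If $|y|\ge2R$, this bound is of the previous form. If $R\le|y|\le2R$, then $y'$ lies in $\{R/2\le|y'|\le2R\}$, which has $w$-mass at most $C/R^2+o(1)$ by (4.4). This contribution is absorbed by the term $24R^4|y|^{-6}\phi$. All other negative terms are absorbed by $2R^2|y|^{-2}\phi^2$ when $R$ is large.

Finally, $q_w\le-|q_w|+2\nu e^{-\tau}w$. Therefore $\mathcal M(\tau)=\int\varphi w+(1+2\nu M)e^{-\tau}$ satisfies, for large $\tau$,
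$$-\mathcal M'\ge\int R^2|y|^{-2}\phi^2w+\int\varphi|q_w|+e^{-\tau}.\tag{4.5}$$
Let $\mathfrak m=\lim\mathcal M$. By (4.4),
$$\mu_T(\{0\})-C/R^2\le\mathfrak m\le\mu_T(\{0\}),\tag{4.6}$$
so $\mathfrak m>0$ for large $R$. Set $E=\mathcal M-\mathfrak m>0$ and $D(\tau)=E(\tau-1)-E(\tau+1)$. Both tend to $0$.

**Step 3: The key inequality.** We claim that there is $C$ such that, for large $\tau$,
$$E(\tau+1)\le CD\log(1/D),\tag{4.7}$$
and $w(\tau)$ gives mass at least $1$ to a ball of radius $(CD\log(1/D))^{1/2}$. It suffices to show that every sequence $\tau_n\to\infty$ has a subsequence along which this holds with some constant.

Set $D_n=D(\tau_n)$, $\lambda_n^2=e^{-\tau_n}$, and $u_n(t,x)=\lambda_n^2u(T+\lambda_n^2t,\lambda_nx)$ for $t\in(-2,-1/2)$. By (4.5), the space-time integral of $|q_n|$ over any bounded set is $O(D_n)$. So is that of $u_n$ over $\{2R<|x|<3R\}$.

Extract a limit flow. It is supported in $\{|x|\le R\sqrt{|t|}\}$, so Lemma 4.4 applies. In particular $\mu_{-1}=8\pi\sum_{j=1}^k\delta_{x_j}$, with distinct points $x_j\in\bar B_R$. Since $\varphi$ vanishes at infinity and equals $1$ on $\bar B_R$, we have $\mathfrak m=8\pi k$. As $R$ is arbitrary, (4.6) also shows that $\mu_T(\{0\})$ is a multiple of $8\pi$.

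Choose $r$ so that the balls $\bar B(x_j,3r)$ are disjoint and contained in $B_{3R}$. Set $F=\bar B_{3R}\setminus\bigcup_jB(x_j,r/2)$. For some $h>0$, $[-1,-1+h]\times F\subset\mathcal O$. During this time, each ball $B(x_j,r/2)$ contains exactly one atom of $\mu_t$. Lemma 4.3 gives
$$\int_{-1}^{-1+h}\!\!\int_Fu_n\le CD_n.$$
After rescaling by $r$, Proposition 4.5 therefore applies around each $x_j$ for large $n$. It yields
$$|m_j-8\pi|+V_j\le CD_n\log(1/D_n)\quad\text{on }[-1,-1+h].$$
Chebyshev's inequality at $t=-1$ provides the required ball.

To get (4.7), average $E$ over this time interval and use its monotonicity. The bubbles contribute $\sum_j(m_j-8\pi)$. The set $F$ contributes $O(D_n)$. The region $|x|\ge3R$ and the term $e^{-\tau}$ contribute $O(D_n)$ by (4.5), because $\varphi\le4R^2|y|^{-2}\phi^2$ there.

**Step 4: Decay.** Inequality (4.7) gives $D(\tau)\ge cE(\tau+1)/\log(1/E(\tau+1))$. Hence $L_n=\log(1/E(2n))$ satisfies $L_{n+1}-L_n\ge c/L_{n+1}$, and so $L_{n+1}^2-L_n^2\ge c$ for large $n$. It follows that $D(\tau)\le E(\tau-1)\le e^{-c\sqrt\tau}$ for large $\tau$. The ball found in Step 3 then has the radius stated in Proposition 4.1. ∎

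## 5. Collapse of a regular polygon

We construct the test functions in Subsection 5.1 and derive differential inequalities in Subsection 5.2. Subsection 5.3 bounds the density, and hence the deaths. A shooting argument concludes in Subsection 5.4.

Throughout, $k\ge2$ is fixed and $R=2\sqrt{k-1}$. Constants $C$ may depend on $k$ and $\nu$, but not on the small parameters $\eta,E_0,\ell_0$. These are chosen in this order.

### 5.1 Test functions

Set $\bar\mu=8\pi\sum_j\delta_{a_j}$ and
$$\Phi(y)=\tfrac14|y|^2-4\log|y^k-R^k|,\qquad\mathcal L=\Delta+\nabla\Phi\cdot\nabla.$$
Then $\nabla\Phi=y/2+K*\bar\mu$. With $X=y-a_0$, the function $\Phi_0=\Phi+4\log|X|$ is smooth near $X=0$. There it has Laplacian $1$, is even in $X_2$, and has gradient $R/2-2(k-1)/R=0$ at $X=0$. Hence, for some real $\alpha$,
$$2X\cdot\nabla\Phi_0=|X|^2+\alpha\operatorname{Re}(X^2)+O(|X|^3).\tag{5.1}$$

**Lemma 5.1.** *There are smooth functions $\Theta,\Psi$, invariant under the symmetries of the polygon, such that:*

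*(i) $\mathcal L\Theta\le-\Theta/4$. The function $\Theta$ is comparable to $\langle y\rangle^{-1}$ away from the vertices, and $|\nabla^j\Theta|\le C_j\langle y\rangle^{-1-j}$.*

*(ii) $0\le\Psi\le1$, $\Psi$ is supported in $B_{\sqrt2R}$, and $0\le\mathcal L\Psi\le C\Theta$.*

*(iii) Near $a_0$, $\Theta=\varepsilon_k|X|^4+O(|X|^5)$ and $\Psi=1-3\varepsilon_k|X|^4+O(|X|^5)$, where*
$$\varepsilon_k=\frac{k^4e^{k-1}}{16(k-1)^2(2^{k/2}-1)^4}\xrightarrow[k\to\infty]{}0.$$

*Proof.* The function $e^{-\Phi}=|y^k-R^k|^4e^{-|y|^2/4}$ is smooth. Since $\Delta\Phi=1$ away from the vertices, $\mathcal Le^{-\Phi}=-e^{-\Phi}$. Let $\Xi$ be $e^{-\Phi}$ divided by its minimum on the circle $|y|=\sqrt2R$. This minimum equals $R^{4k}(2^{k/2}-1)^4e^{-R^2/2}$, so $\Xi=\varepsilon_k|X|^4+O(|X|^5)$. Also $\varepsilon_k\to0$, because $e<4$.

Let $\chi$ be a radial cutoff vanishing on $B_{2R}$ and equal to $1$ outside $B_{3R}$. At infinity, $\mathcal L|y|^{-1}=-\frac12|y|^{-1}+O(|y|^{-3})$. Hence $\Theta=\Xi+\epsilon\chi/|y|$ satisfies (i) for small $\epsilon>0$.

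Let $f$ be smooth, convex and non-increasing, with $f(z)=1-3z$ near $0$ and $f=0$ on $[1/2,\infty)$. Set $\Psi=f(\Xi)$ in $B_{\sqrt2R}$ and $\Psi=0$ elsewhere. Then $\mathcal L\Psi=f''(\Xi)|\nabla\Xi|^2-f'(\Xi)\Xi$ in this ball, which gives (ii). ∎

### 5.2 Differential inequalities

Fix $r\le1/4$ such that the balls $\bar B(a_j,3r)$ are disjoint. Fix a radial function $\phi_0\ge0$ in $C_c^\infty$ with $\int\phi_0=\int|y|^2\phi_0=1$. For $\sigma\in[3/2,13/2]$, set $\rho_0^2=\sigma E_0/8\pi$ and
$$w(0,y)=(8\pi+E_0)\sum_j\rho_0^{-2}\phi_0\Big(\frac{y-a_j}{\rho_0}\Big),\qquad u_0(x)=\ell_0^{-2}w(0,x/\ell_0).$$
The solution $u$ has the symmetries of the polygon.

Dilate $u$ as in Subsection 3.1, with $\ell=\ell_0$ at $\tau=0$, and localise $w$ around $a_0$. We choose $\ell$ so that $\int X_1v=0$. By symmetry, this means $\xi=a_0$. Define
$$Z=\int\Theta w,\qquad E=\frac1k\int\Psi w-8\pi,\qquad L=\log\frac1E,\qquad\lambda=\log\ell^{-2},\qquad\delta=100\sqrt{\varepsilon_k}.$$
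By Lemma 5.1,
$$I_4+|m-8\pi-E|\le CZ,\qquad I_3\le C\sqrt{VZ},\qquad\omega\le CZ+\|q\|_1.\tag{5.2}$$
Let $[0,\tau^*)$ be the maximal interval on which $w$ and $\ell$ are defined and
$$E<V<7E,\tag{B1}$$
$$Z<\eta E,\qquad L<\delta\sqrt\lambda,\qquad\|q\|_1<E^2,\qquad\|w\|_1<k(8\pi+2E_0).\tag{B2}$$
In particular $0<E<2E_0$ there.

The derivative of $\int X_1v$ with respect to $\log\ell$ is $-Rm+O(Z)$, which stays away from $0$. So the implicit function theorem defines $\ell$ as a $C^1$ function, and (3.2) applied to $X_1\zeta$ gives $|\beta|\le C$.

At $\tau=0$ we have $Z=O(E_0^2)$, $E=E_0+O(E_0^2)$ and $V/E=\sigma+O(E_0)$. Hence $\tau^*>0$ for small $E_0$ and $\ell_0$; the bound on $q$ follows from (5.7) below.

**Proposition 5.2.** *Set $\widetilde V=V+\frac\alpha4\int\operatorname{Re}(X^3\bar X)v$ and $A=\int\psi_*v$. On $[0,\tau^*)$, we have $\beta=\frac12+O(E)$, $|\widetilde V-V|\le CZ$, $|A|\le C\sqrt{EZ}$, and*
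$$Z'\le-\tfrac14Z+C\mathcal T+CE^{3/2},\tag{5.3}$$
$$-2\varepsilon_k\mathcal T-CE^{3/2}\le E'\le CZ+CE^{3/2},\tag{5.4}$$
$$\widetilde V'=V-4E+O\big(\sqrt{E(Z+\mathcal T)}+E^{3/2}\big),\tag{5.5}$$
$$A'\le7V-\frac L{4\pi}\mathcal T+C\sqrt{EZ}+CLE^{3/2}.\tag{5.6}$$

*Proof.* **Step 1: Local identities.** The bounds on $\widetilde V-V$ and $A$ follow from (5.2). The other bubbles are centred at their vertices, so on $B(a_0,2r)$,
$$b=\nabla\Phi_0+(\beta-\tfrac12)y+O(E).$$
Taking $\psi=X_1$ in (3.3) gives $\beta=\frac12+O(E)$. Thus $b=\nabla\Phi_0+O(E)$.

By (3.3), (3.7), (5.1) and (5.2),
$$V'=V-4E+\alpha\mathcal Q+O(\sqrt{EZ}+E^{3/2}),$$
$$\frac d{d\tau}\int\operatorname{Re}(X^3\bar X)v=-4\mathcal Q+O(\sqrt{E\mathcal T}+Z+E^{3/2}).$$
Combining them gives (5.5).

For (5.6), note that $s\le1$ on the support of $v$. Pairs with $\max(s,s')>\sqrt E$ contribute at most $V^2/\sqrt E$ to $\mathcal T$, because $d^2\le\min(s,s')$. Hence
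$$\iint d^2\log\frac1{\max(s,s')}\,vv\ge\frac L2\big(\mathcal T-CE^{3/2}\big).$$
Moreover $|m-8\pi|\int s|\log s|v\le CEI_1\le CE^{3/2}$, and $|\int\nabla\psi_*\cdot b\,v|\le C(I_3+EV)$. Now (5.6) follows from (3.3) and (3.9).

**Step 2: Global identities.** Let $\varphi$ be $\Theta$ or $\Psi$, and let $c_\varphi$ be its coefficient of $|X|^4$. Set $H_\varphi(a_j,a_j)=0$. Since $\nabla\varphi(a_j)=0$, expanding (3.2) around $\bar\mu$ gives
$$\frac d{d\tau}\int\varphi w=\int\mathcal L\varphi\,w-\frac1{4\pi}\iint H_\varphi\,d(w-\bar\mu)\,d(w-\bar\mu)+O(E^2).$$
Let $v_j$ be the rotated copies of $v$, and write
$$w-\bar\mu=\sum_j(v_j-m\delta_{a_j})+\varpi,\qquad\int\langle y\rangle^{-1}d|\varpi|\le CE.$$
We have $|H_\varphi(x,y)|\le C\langle x\rangle^{-1}\langle y\rangle^{-1}$. Also, for $x\in B(a_j,2r)$,
$$|H_\varphi(x,y)-H_\varphi(a_j,y)|\le C|x-a_j|\langle y\rangle^{-1}.$$
Indeed, when $|y-a_j|\ge2|x-a_j|$, one differentiates in $x$ and uses $|\nabla^2\varphi(x)|\le C|x-a_j|^2$. Otherwise both terms are $O(|x-a_j|^2)$.

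All terms involving $\varpi$ are therefore $O(E^2+EI_1)=O(E^{3/2})$. Between distinct bubbles $H_\varphi$ is smooth, so by centring these terms are $O(V^2)$.

A single bubble contributes
$$\iint\big[H_\varphi(X,Y)-H_\varphi(X,0)-H_\varphi(0,Y)\big]v\,v.$$
For the part $c_\varphi|X|^4$ of $\varphi$, this equals $-8c_\varphi\mathcal T$ by (3.10). For the remainder, which vanishes to fifth order, the same two cases bound the bracket by $C|Y||X|^2$ when $|Y|\le|X|$. Its integral is $O(I_1V)$. We conclude that
$$\frac d{d\tau}\int\varphi w=\int\mathcal L\varphi\,w+\frac{2kc_\varphi}\pi\mathcal T+O(E^{3/2}).$$
Lemma 5.1 now gives (5.3) and (5.4). ∎

Since $\mathcal T\le mV$, (5.4) implies $|L'|\le C$. Also $\beta\ge1/4$, so $\lambda\ge\lambda(0)+\tau/2$ and $t\le2\ell_0^2$.

### 5.3 *A priori* bound on the density

**Proposition 5.3.** *There is a universal $p_*$ such that, for $\eta$, $E_0$ and $\ell_0$ small enough, $\|w\|_2^2\le E^{-p_*}$ on $[0,\tau^*)$.*

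*Proof.* Fix $\epsilon_1=\epsilon_0^2/16$, with $\epsilon_0$ from Lemma 3.1. The constant $c_1$ of Lemma 3.4 is then universal. Set $p=2+4/c_1$ and $p_*=p+1$.

Fix $\tau_1<\tau^*$ and write $E_1=E(\tau_1)$. If $\tau_1\le2E_1^2$, then (2.3) gives $\|w(\tau_1)\|_\infty\le C/E_0$, which is enough. Otherwise, $E\in[E_1/2,2E_1]$ on $[\tau_1-2E_1^2,\tau_1]$.

Let $\tau_2\in[\tau_1-E_1^2,\tau_1]$ and $h_*=E_1^p$. On $[\tau_2-E_1^2,\tau_2]$, apply Lemma 3.4 with $h=h_*+\tau_2-\tau$:
$$hW'\ge c_1W\mathbf 1_{\{P\ge\epsilon_1\}}-C_1E_1.$$
For any fixed $h_0\ge h$, the monotonicity of $W$ in $h$ and the inequality $1-e^{-x}\ge x-x^2/2$ give
$$W\ge\frac{mV}{4h_0}-\frac{CI_4}{h_0^2}\ge\Big(\frac1{h_0}-\frac{C\eta}{h_0^2}\Big)E_1.$$
Choose $h_0$, then $\eta$, then $E_0$ small. This ensures $W\ge(1+2C_1/c_1)E_1$, so that $hW'\ge c_1W/2$ as long as $P\ge\epsilon_1$.

If $P\ge\epsilon_1$ held on the whole interval, we would get
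$$W(\tau_2)\ge E_1(E_1^2/h_*)^{c_1/2}=1/E_1>m^2,$$
which is impossible. So $P<\epsilon_1$ at some time. Afterwards $P$ increases by at most $CE_1\log(1/h_*)$. Hence $P(\tau_2)\le2\epsilon_1$.

It follows that every ball of radius $\sqrt{h_*}$ has $v$-mass at most $(2e^{1/2}\epsilon_1)^{1/2}\le\epsilon_0/2$ at time $\tau_2$. By (B2), the mass outside the bubbles is $\|w\|_1-km\le CE_0$. Lemma 3.1(i) thus gives
$$\|w(\tau_1)\|_2^2\le C/h_*\le E_1^{-p_*}.\qquad∎$$

### 5.4 Shooting argument: Proof of Theorem 2

Assume that $(p_*+2)\delta<\kappa/2$. Since $\varepsilon_k\to0$, this holds for all $k\ge k_0(\kappa)$. It holds for all $k\ge2$ when $\kappa$ exceeds a universal constant.

**Step 1: The bounds (B2) improve.** Since $t\le2\ell_0^2$, (2.2) gives $\|w\|_1\le k(8\pi+\frac32E_0)$ for small $\ell_0$.

Split the death term according to whether $u\le\ell^{-1}$ or $u>\ell^{-1}$. For small $\ell$, (2.4) gives
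$$\|q\|_1\le C\ell+e^{-\kappa\sqrt{\lambda/2}}\|w\|_2^2.\tag{5.7}$$
By Proposition 5.3 and $E>e^{-\delta\sqrt\lambda}$, this is at most $E^2/2$ for small $\ell_0$.

Next, $|A/E|\le C\sqrt\eta$ and $|L'|\le C$. For small $\eta$ and $E_0$, (5.6) therefore gives $(A/E)'\le50-L\mathcal T/(4\pi E)$. Hence
$$\int_{\tau_1}^{\tau_2}\frac{L\mathcal T}E\le650\,(1+\tau_2-\tau_1).\tag{5.8}$$
By (5.4), $L'\le2\varepsilon_k\mathcal T/E+C\sqrt E$. Multiplying by $2L$ and using (5.8), we obtain for small $E_0$
$$L(\tau)^2\le L(0)^2+2700\,\varepsilon_k(1+\tau).$$
Recall that $\delta^2=10^4\varepsilon_k$ and $\lambda\ge\lambda(0)+\tau/2$. So $L^2\le\frac34\delta^2\lambda$ for small $\ell_0$.

Finally, (5.3) and the upper bound on $L'$ give
$$(Z/E)'\le-\tfrac14Z/E+C\mathcal T/E+C\sqrt E.$$
Set $L_0=\log(1/2E_0)\le L$. By (5.8), $Z/E\le C/L_0$, which is at most $\eta/2$ for small $E_0$.

Suppose now that $\tau^*<\infty$. Then $E$ and $\ell$ are bounded below on $[0,\tau^*)$. By Proposition 5.3 and Lemma 3.1(ii), the solution extends beyond $\tau^*$, and so does $\ell$. The bounds (B2) remain strict at $\tau^*$. Therefore $\varrho:=V/E$ equals $1$ or $7$ at $\tau^*$.

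**Step 2: Choice of $\sigma$.** By (5.4), (5.5), (5.8) and the bound on $Z/E$,
$$\varrho(\tau_2)-\varrho(\tau_1)=\int_{\tau_1}^{\tau_2}(\varrho-4)\,d\tau+O\big(L_0^{-1/2}(1+\tau_2-\tau_1)\big).$$
For small $E_0$, it follows that $\varrho$ can neither rise from $2$ to $3$ nor fall from $6$ to $5$ on $[0,\tau^*)$.

Let $\Sigma_-$ be the set of $\sigma$ for which $\varrho<2$ at some time before $\tau^*$. Define $\Sigma_+$ likewise with $\varrho>6$. We have just shown that these sets are disjoint. They are open in $[3/2,13/2]$ by continuous dependence on the initial datum. Moreover $3/2\in\Sigma_-$ and $13/2\in\Sigma_+$.

By connectedness, some $\sigma$ belongs to neither set. For this value, $2\le\varrho\le6$ on $[0,\tau^*)$, so $\tau^*=\infty$ by Step 1.

**Step 3: The singularity.** We have $T=\int_0^\infty\ell^2d\tau\le2\ell_0^2$ and $\ell\to0$. The ball $B_{\sqrt2R\ell}$ has $u_t$-mass at least $\int\Psi w>8\pi k$. Hence $T^*=T$ and $\mu_T(\{0\})\ge8\pi k$.

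The total mass stays below $8\pi k+1$ for small $E_0$. By Proposition 4.1, $\mu_T(\{0\})=8\pi k$ and $\mu_T$ has no other atom. This proves (a).

It also gives $\limsup\int\Psi w\le8\pi k$, that is, $E\to0$. Consequently $V$, $Z$ and $m-8\pi$ tend to $0$, so $w(\tau)\to\bar\mu$ vaguely. Finally, $d\ell^2/dt=-2\beta\to-1$, so $\ell^2\sim T-t$. This proves (b), and completes the proofs of Theorem 2 and Theorem 1(b). ∎
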